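\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\sT}{\mathsf{T}}
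\newcommand{\sK}{\mathsf{K}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\loc}{\mathrm{loc}_p}
\newcommand{\Hg}{\mathrm{Hg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Interpolation of generalized Heegner cycles over universal deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq5$ be split, inert or ramified in an imaginary quadratic field. Under residual hypotheses, we construct two bounded Iwasawa cohomology classes over the big Hecke algebra. Every generalized Heegner class, of any even weight and any level and slope at $p$, is a combination of their specializations with purely local coefficients. The number two is optimal: the classes are independent, and no single class interpolates, whatever its order of growth. The distribution valued classes over Coleman families factor through our two classes, which bounds their denominators.
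\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\geq5$ be a prime and $K$ an imaginary quadratic field, in which $p$ may be split, inert or ramified. Let $N$ be an integer prime to $p$, all of whose prime factors split in $K$. For split $p$, B\"uy\"ukboduk and Lei \cite{BL} proved that the generalized Heegner cycles of \cite{BDP} vary along a Coleman family of slope $h$ as a distribution of order $h$. They bounded its denominators assuming an integrality property (IntPR) of a Perrin-Riou map.

A Coleman family is only a curve in a Galois deformation space, and it misses all forms of infinite slope. One would like a single class that interpolates the cycles over the whole space. We show that there is no such class, and that two classes suffice, for all three types of $p$. The argument has three steps.
\begin{itemize}
\item In Section~\ref{sec:local}, we show that the universal representation of the $p$-adic Langlands correspondence, restricted to the torus $(K\otimes\Qp)^\times/\Qp^\times$, is the sum of two copies of the regular representation.
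\item In Section~\ref{sec:GHC}, we evaluate the class of a CM point of infinite level on generators of the two copies. This gives the two classes.
\item In Section~\ref{sec:optimal}, we prove that they are independent, by comparing the non-vanishing of Heegner points with the vanishing of universal norms at supercuspidal forms of weight two.
\end{itemize}
We return to Coleman families in Section~\ref{sec:coleman}.

\subsection{Set up}
Fix embeddings of $\overline\QQ$ into $\mathbb C$ and $\overline\QQ_p$, and an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\cong\ZZ/N$. Let $\cO$ be the ring of integers of a finite extension of $\Qp$ containing $K$, with uniformizer $\varpi$ and residue field $\FF$. We enlarge it when convenient. For a newform $g$ of even weight and trivial character, $V_g$ is the twist of Deligne's representation with cyclotomic determinant. Fix such a form $f$ of level $N$. Let $\bar\rho$ be the reduction of $V_f$, let $\bar\rho_p=\bar\rho|_{G_{\Qp}}$, and let $\omega$ be the mod $p$ cyclotomic character. We assume throughout:
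\begin{itemize}
\item[\textbf{(Res)}] $\bar\rho|_{G_K}$ is absolutely irreducible.
\item[\textbf{(Loc)}] If $p$ is inert or ramified, $\bar\rho_p$ is not a twist of $\mat1*0\omega$, where $*$ may be zero. If $p$ splits, $\bar\rho_p$ is absolutely irreducible.
\end{itemize}
The hypothesis (BI) of \cite{BL} implies (Res). For split $p$, (Loc) is what their hypothesis (Irr) requires in positive slope.

\subsubsection{The Hecke algebra}
Put $G=\PGL_2(\Qp)$. For $U\subset G$ compact open, let $Y_U/\QQ$ be the modular curve for $\PGL_2$ of level $\Gamma_0(N)$ away from $p$ and $U$ at $p$. Set
\[
\tH=\varprojlim_U H^1_{\text{\'et}}(Y_{U,\overline\QQ},\cO(1))_\m,
\]
where $\m$ is the maximal ideal attached to $\bar\rho$. Let $R$ be the closed $\cO$-algebra of endomorphisms of $\tH$ generated by the $T_\ell$ with $\ell\nmid Np$. It is a quotient of the universal deformation ring of $\bar\rho$ with cyclotomic determinant, unramified outside $Np$. We write $\rho$ for the resulting representation over $R$.

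A \emph{point} is a local homomorphism $x:R\to\cO'$, where $\cO'$ is the ring of integers of a finite extension. It is \emph{classical} if it comes from a newform of even weight, trivial character and level dividing $Np^\infty$. Every such newform that lifts $\bar\rho$ gives a point.

Emerton's local-global compatibility (Theorem~\ref{thm:emerton}) provides an isomorphism $\tH\cong\Hom_R(\Pi,\TT)$. Here $\TT$ is a $G_\QQ$-representation, finite over $R$, and $\Pi$ is the representation of $G$ attached to $\rho|_{G_{\Qp}}$. We write $\TT_x,\Pi_x$ for their specializations and put $\VV_x=\TT_x[1/p]$. If $x$ comes from $g$, then $\VV_x$ is a sum of copies of $V_g$, with only one copy when $g$ is new at $N$.

\subsubsection{Test vectors}
Put $K_p=K\otimes\Qp$ and $\cT=K_p^\times/\Qp^\times\subset G$. For $s\geq1$, let $\cT_s$ be the image of $(\Zp+p^s\cO_K\otimes\Zp)^\times$. Let $c$ be prime to $Np$, let $K_n$ be the ring class field of conductor $n$, and put $\cG_c=\Gal(K_{cp^\infty}/K)$. The Artin map $t\mapsto\sigma_t$ sends $\cT$ to $\cG_c$ and identifies $\cT_s$ with $\Gal(K_{cp^\infty}/K_{cp^s})$. Set
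\[
\TT_c^\ac=\TT\otimes_RR[[\cG_c]],
\]
with $G_K$ acting tautologically on the second factor. Cohomology of number fields always means cohomology of the maximal extension unramified outside $Npc$.

Let $\chi$ be a continuous character of $\cG_c$. It is \emph{locally algebraic} if $\chi(t)=(t/\bar t)^j$ on some $\cT_s$, with $j\in\ZZ$. A \emph{test vector of level $s$} for $(x,\chi)$ is a vector $v\in\Pi_x[1/p]$ with $tv=\chi(t)^{-1}v$ for $t\in\cT_s$. In Section~\ref{sec:GHC} we attach to it a class
\[
\fz_c(v,\chi)\in H^1(K,\VV_x\otimes\chi).
\]
For $x$ classical and $v$ locally algebraic, these are the generalized Heegner classes (Proposition~\ref{prop:compare}).

Finally, for a complete local ring $A$ put $\cC_0(\cT,A)=\varprojlim_n\cC_c^\infty(\cT,A/\m_A^n)$, with the action $(t\phi)(u)=\phi(t^{-1}u)$.

\subsection{Results}
By Theorem~\ref{thm:local}, there is an $R[\cT]$-linear isomorphism $\Pi\cong\cC_0(\cT,R)^{\oplus2}$. We fix one. A test vector $v$ of level $s$ then becomes a pair of functions $(\phi_1,\phi_2)$, and we define its \emph{local periods} by
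\begin{equation}\label{eq:periods}
\ell_i(v,\chi)=\sum_{u\in\cT/\cT_s}\phi_i(u)\chi(u)^{-1}\qquad(i=1,2).
\end{equation}
These involve only $\rho|_{G_{\Qp}}$, $\chi|_\cT$ and $v$. In particular, they do not depend on $c$.

\begin{theorem}\label{thm:A}
For each $c$ prime to $Np$, there is a unique pair of classes $\bz^{(1)}_c,\bz^{(2)}_c\in H^1(K,\TT_c^\ac)$ such that
\begin{equation}\label{eq:main}
\fz_c(v,\chi)=\ell_1(v,\chi)\,\bz^{(1)}_c(x,\chi)+\ell_2(v,\chi)\,\bz^{(2)}_c(x,\chi)
\end{equation}
for all classical points $x$, all locally algebraic $\chi$ and all locally algebraic test vectors $v$.
\end{theorem}

The next result shows that one class cannot do the same work, even if arbitrary interpolation factors are allowed. We take $c=1$ and omit it from the notation. Write $\cG=\Gamma_\ac\times\Delta$ with $\Gamma_\ac\cong\Zp$ and $\Delta$ finite, and put $\cR=R[[\cG]]$. Let $\cH_h$ be the space of power series of logarithmic order $h$ on $\Gamma_\ac$, and $\cH_h^+$ its integral part, as in \cite[\S1.1]{BL}.

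\begin{theorem}\label{thm:B}
There is a non-zero-divisor $\fd\in\cR$ with the following properties.
\begin{itemize}
\item[i)] If $\fd(x,\chi)\neq0$, then $\bz^{(1)}(x,\chi)$ and $\bz^{(2)}(x,\chi)$ are linearly independent.
\item[ii)] Fix a locally algebraic $\chi$ and a class $y\in H^1(K,\TT\otimes\chi)$. Suppose that $y(x)$ and $\fz(v,\chi)$ are linearly dependent for all classical $x$ and all locally algebraic test vectors $v$. Then $y(x)=0$ at every point with $\fd(x,\chi)\neq0$.
\item[iii)] Let $h\geq0$ and $y\in H^1(K,\TT^\ac)\,\widehat\otimes_{\Zp[[\Gamma_\ac]]}\,\cH_h$. If $y(\chi)$ satisfies the hypothesis of \textup{(ii)} for every locally algebraic $\chi$, then $y$ vanishes wherever $\fd\neq0$.
\end{itemize}
\end{theorem}

Now let $\f$ be a Coleman family of slope $h$ through a non-critical $p$-stabilization of $f$, over a small open disc with ring of functions $\Lambda\cong\cO[[u]]$. Let $\bl$ be its $U_p$-eigenvalue and $\TT_\f$ its Galois lattice, normalized as in Section~\ref{sec:coleman}. The classes $\bz_c^{(i)}$ specialize to $\bz_c^{(i)}(\f)\in H^1(K,\TT_\f\,\widehat\otimes\,\cO[[\cG_c]])$. Let $\gamma$ generate $\cT_1$, and put $\mathsf n(m)=\lfloor\log_pm\rfloor$ and $\mathsf n(0)=0$.

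\begin{theorem}\label{thm:C}
There are analytic functions $\cL_1,\cL_2$ of the weight and of $\chi$ such that
\[
\fz_{\f,c}:=\cL_1\,\bz_c^{(1)}(\f)+\cL_2\,\bz_c^{(2)}(\f)
\]
interpolates the $p$-stabilized generalized Heegner classes of $\f$, in the sense of \eqref{eq:coleman}. For every $e\geq0$, they have expansions
\[
\cL_i=\sum_{m\geq0}\bl^{-e-\mathsf n(m)}\,b_{i,m}\,(\gamma^{p^e}-1)^m,\qquad b_{i,m}\in\Lambda[[\cG_c]].
\]
In particular, if $p^e$ is the exponent of the $p$-part of $\Delta$, then $\fz_{\f,c}$ defines a class in $H^1(K_c,\TT_\f\,\widehat\otimes\,\cO[[\cG]])\,\widehat\otimes\,p^{-\lceil eh\rceil}\cH_h^+$.
\end{theorem}

This gives the integrality in the main theorem of \cite{BL} without (IntPR), with an explicit constant, and for non-split $p$ as well. The constant is $0$ when $p$ does not divide the class number of $K$. It refers to our normalization of the lattice and of the cycles; we have not matched these with the normalizations of \cite{BL}.

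\begin{remark}
We do not treat the residual representations excluded by (Loc). We do not determine the zeros of $\fd$. Theorem~\ref{thm:B} allows any order of growth in the anticyclotomic variable, but it concerns only classes that are bounded in the deformation variables.
\end{remark}

\subsection{Related prior work}
For Hida families, see Howard \cite{Ho} and Disegni \cite{Di}. Jetchev--Loeffler--Zerbes \cite{JLZ} interpolate over Coleman families, with no condition on the splitting of $p$, after inverting $p$. Their method is extended in \cite{Ro,Wa}. All these results require finite slope. A construction for positive slope families through completed cohomology, by B\"uy\"ukboduk, Pollack and Sasaki, is announced in \cite[\S1.3]{BL}. Nakamura \cite{Na} used Emerton's theorem to interpolate Kato's classes over deformation rings, and this was our model.

For one non-ordinary form of weight two and level prime to $p$, pairs of bounded $\sharp/\flat$ Heegner classes appear in \cite{CCSS,BBL}. Theorem~\ref{thm:C} is a factorization of the same kind. Restrictions of mod $p$ representations to tori were studied by Morra \cite{Mo} and Chen--Wang \cite{CW}. Proposition~\ref{prop:modp} is close to their work, and we prove it directly in the form we need. The lemmas of \S\ref{subsec:wt2} adapt arguments of Scholze \cite{Sc}, Cornut \cite{Cor} and Burungale--Skinner--Wan \cite{BSW}.

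\section{The $p$-adic Langlands correspondence restricted to a torus}\label{sec:local}

\subsection{Completed homology}
The group $G$ acts on the right on $Y_\infty=\varprojlim Y_U$ and on $\tH$. Let $\sK=\PGL_2(\Zp)$, with principal congruence subgroups $\sK(n)$. If $U$ is pro-$p$, then $Y_\infty\to Y_U$ is a $U$-torsor, because $\PGL_2(\QQ)$ has no element of order $p$. A continuous $\cO[U]$-module $W$, finite over $\cO$, then gives a sheaf $\mathcal W$ on $Y_U$. Since $Y_U$ is affine, $H^1$ is right exact, so
\begin{equation}\label{eq:control}
H^1_{\text{\'et}}(Y_{U,\overline\QQ},\mathcal W(1))_\m=\tH\otimes_{\cO[[U]]}W=:\tH\otimes_UW.
\end{equation}
This module is $\cO$-free when $W$ is, since $H^0(Y_{U,\overline\QQ},\mathcal W/\varpi)$ is Eisenstein. Put $H_U=\tH\otimes_U\cO$.

\begin{theorem}[Emerton]\label{thm:emerton}
There are a finitely generated $R$-module $M$ and an $R[G]$-module $\Pi=\varprojlim\Pi/\m^n$ with the following properties. Put $\TT=\rho\otimes_RM$ and $\bar\pi=\Pi/\m$.
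\begin{itemize}
\item[i)] Each $\Pi/\m^n$ is smooth and free over $R/\m^n$, and $\Pi$ corresponds to $\rho|_{G_{\Qp}}$ under the $p$-adic Langlands correspondence.
\item[ii)] $\tH\cong\Hom_R(\Pi,\TT)$, equivariantly for $R$, $G$ and $G_\QQ$.
\item[iii)] If $\bar\rho_p$ is absolutely irreducible, $\bar\pi$ is irreducible and supersingular. Otherwise $\bar\pi$ is an extension of two irreducible principal series, or, up to twist, it has a filtration with successive quotients $\mathrm{St}$, $\mathbf 1$ and an irreducible principal series. It has no one-dimensional quotient.
\end{itemize}
\end{theorem}

This is \cite[\S3.3 and Theorem 6.2.13]{Em} in dual form; compare \cite[\S2]{Na}. Emerton assumes that $\bar\rho$ is absolutely irreducible and that $\bar\rho_p$ is not a twist of $\mat1*0\omega$ or $\mat1*01$. The last case cannot occur here, as $\det\bar\rho_p=\omega$ is not a square. He writes completed cohomology for $\mathrm{GL}_2$ as the tensor product of the Galois representation, $\Pi$, and a coadmissible representation at the primes dividing $N$. The module $M$ comes from the $\cO$-dual of the $\Gamma_0(N)$-invariants of the last factor. To pass to $\PGL_2$, one takes coinvariants under the centre, which acts through the Hecke algebra.

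A basis of $\Pi$ identifies $\tH$ with a product of copies of $\TT$. Hence $\TT$ is faithful over $R$ and has no $p$-torsion. For $v\in\Pi$ we write $\ev_v:\tH\to\TT$ for evaluation at $v$, and likewise for $v$ in a base change of $\Pi$.

\subsection{The torus}
Write $\cO_K\otimes\Zp=\Zp[\theta]$ with $\theta^2=d\in\Zp$. We embed $K_p$ in $M_2(\Qp)$ so that
\[
t_b:=1+bp\theta\longmapsto\mat1b{p^2db}1 .
\]
Then $\cT_s=\{t_b:b\in p^{s-1}\Zp\}\cong\Zp$. With $\beta=\mat p001$, we have for all $b\in\Qp$
\begin{equation}\label{eq:limit}
\beta^{-n}t_{p^nb}\beta^n=\mat1b{p^{2n+2}db}1\longrightarrow\mat1b01\qquad(n\to\infty).
\end{equation}
Write $\cT=\Gamma\times C$, where $\Gamma\cong\Zp$ contains $\cT_1$. The group $C$ is $\ZZ/(p+1)$, $\ZZ/2$ or $\ZZ/(p-1)\times\ZZ$, according as $p$ is inert, ramified or split. So $\FF[C]$ is a finite product of principal ideal domains. Write $\FF[[\Gamma]]=\FF[[X]]$, where $1+X$ generates $\Gamma$.

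\begin{proposition}\label{prop:modp}
We have $X\bar\pi=\bar\pi$, and $\bar\pi[X]$ is free of rank two over $\FF[C]$.
\end{proposition}

\begin{proof}
\emph{The supersingular case.} By \cite{BaL,Br}, $\bar\pi$ is the cokernel of the Hecke operator $\sT$ on $\text{c-Ind}_\sK^G\sigma$, where $\sigma$ is a twist of $\mathrm{Sym}^r\FF^2$. The symmetry $r\leftrightarrow p-1-r$ allows us to assume $r\leq p-2$.

View the induced representation as a sum of copies $\sigma_a$ of $\sigma$ over the vertices $a$ of the tree. Then $\sT$ is a sum of rank one maps $\sigma_a\to\sigma_{a'}$ over adjacent vertices. Such a map evaluates a form of degree $r$ at the point of $\mathbb P^1(\FF_p)$ attached to $a'$. Its image is spanned by the $r$-th power of the linear form attached to $a$. So any $r+1$ of the maps leaving a vertex are jointly injective, and any $r+1$ of those entering it are jointly surjective.

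Let $S_n$ be the set of classes of lattices with multiplier ring $\Zp[p^n\theta]$, and put $V_n=\bigoplus_{a\in S_n}\sigma_a$. For $n\geq1$, a vertex of $S_n$ has one neighbour in $S_{n-1}$ and $p$ in $S_{n+1}$. A vertex of $S_0$ has at least $p-1$ neighbours in $S_1$, and the others are in $S_0$. It follows that, for all $n\geq0$, the components
\[
\sT^+:V_n\to V_{n+1}\qquad\text{and}\qquad\sT^-:V_{n+1}\to V_n
\]
of $\sT$ are injective and surjective respectively. On $V_n$ with $n\geq1$ we have $\sT=\sT^++\sT^-$.

For $n\geq1$, the group $\cT$ is transitive on $S_n$ with stabilizer $\cT_n$. A generator of $\cT_n$ acts on $\sigma_a$ through a non-trivial unipotent element of $\PGL_2(\FF_p)$, hence by a single Jordan block. Therefore
\[
V_n\cong\FF[C][X]/(X^{d_n}),\qquad d_n=(r+1)[\Gamma:\cT_n].
\]
Let $n\geq0$ and $w\in V_{n+1}$. Then $\sT^+w$ is killed by $X^{d_{n+1}}$, so it lies in $XV_{n+2}$. Since $\sT^-w=-\sT^+w$ in $\bar\pi$, the image of $V_n$ in $\bar\pi$ is contained in that of $XV_{n+2}$. This proves $X\bar\pi=\bar\pi$.

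Let $\pi_n\subset\bar\pi$ be the image of $V_{\leq n}=V_0\oplus\dots\oplus V_n$. As $\sT^+$ is injective, we have
\[
\pi_n=V_{\leq n}/\sT V_{\leq n-1},\qquad\pi_0=V_0,\qquad\pi_n/\pi_{n-1}=V_n/\sT^+V_{n-1}.
\]
These graded pieces are projective over $\FF[C]$. This is automatic when $C$ is finite. In the split case each piece is a direct sum indexed by a set of vertices, which the factor $\ZZ$ of $C$ permutes freely. Hence $\bar\pi$ is projective over $\FF[C]$, and so is its submodule $\bar\pi[X]$.

To find the rank, tensor everything with one of the fields in the total fraction ring of $\FF[C]$. Let $n\geq3$. Then $\pi_n$ has dimension $d_n$, and it is the sum of the images of the cyclic modules $V_n$ and $V_{n-1}$. The map $\sT^-:V_{n-1}\to V_{n-2}$ has a non-zero kernel, which $\sT^+$ embeds in the kernel of $V_n\to\pi_n$. So $X^{d_n-1}$ kills $\pi_n$, and $\pi_n$ is not cyclic. Thus $\pi_n[X]$ has dimension two for all $n\geq3$, as required.

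\emph{The remaining cases.} Here $p$ is not split, so $\cT$ acts simply transitively on $\mathbb P^1(\Qp)$. A principal series therefore restricts to $\cC^\infty(\cT,\FF)$, and $\mathrm{St}$ restricts to its quotient by the constants. Both are $X$-divisible. The dual of $\bar\pi$ is finitely generated over $\FF[C][[X]]$, of rank two on each factor. So it suffices to prove that $\bar\pi$ is $X$-divisible. This is clear for an extension of two principal series.

In the last case, let $\mu\neq0$ be a $\Gamma$-invariant linear form on $\bar\pi$. It factors through $\pi'=\bar\pi/\mathrm{St}$ and is non-zero on $\mathbf 1\subset\pi'$. Let $B=TN_B$ be the upper triangular Borel subgroup. By \eqref{eq:limit}, a limit point of the forms $\mu\circ\beta^n$ is $N_B$-invariant, and it is still non-zero on $\mathbf 1$. Write $\pi'/\mathbf 1=\mathrm{Ind}_B^G\eta$, so that $\eta\neq1$. Its $N_B$-coinvariants are $\eta$, because $\Qp$ has no $\FF$-valued Haar measure. Hence $\pi'_{N_B}=\mathbf 1\oplus\eta$, and Frobenius reciprocity gives a non-zero map $\pi'\to\mathrm{Ind}_B^G\mathbf 1$. The constituents of the target are $\mathbf 1$ and $\mathrm{St}$, so the image is $\mathbf 1$. This contradicts Theorem~\ref{thm:emerton}(iii).
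\end{proof}

\begin{theorem}\label{thm:local}
There is an isomorphism of $R[\cT]$-modules $\Pi\cong\cC_0(\cT,R)^{\oplus2}$.
\end{theorem}

\begin{proof}
An equivariant map from $\cC_c^\infty(\cT,R/\m^n)$ to a smooth module $W$ amounts to a trace-compatible sequence $e_s\in W^{\cT_s}$, namely the images of the functions $1_{\cT_s}$. On $\bar\pi$, the traces and the operators $t-1$, for $t$ a generator of $\cT_s$, are unit multiples of powers of $X$. So Proposition~\ref{prop:modp} shows that the traces $\bar\pi^{\cT_{s+1}}\to\bar\pi^{\cT_s}$ are surjective and that $H^1(\cT_s,\bar\pi)=0$.

Choose two trace-compatible sequences in $\bar\pi$ whose traces to $\bar\pi^\Gamma=\bar\pi[X]$ form an $\FF[C]$-basis. The resulting map $\cC_c^\infty(\cT,\FF)^2\to\bar\pi$ is bijective on $X$-torsion, and its source is $X$-divisible. Hence it is an isomorphism.

The kernel of $\Pi/\m^{n+1}\to\Pi/\m^n$ is a sum of copies of $\bar\pi$. By the vanishing of $H^1$ and the surjectivity of traces, the two sequences lift successively to every $\Pi/\m^n$. The lifted maps are maps of free $R/\m^n$-modules that are bijective modulo $\m$, so they are bijective.
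\end{proof}

\section{Generalized Heegner cycles and their interpolation}\label{sec:GHC}

\subsection{CM points of infinite level}
Let $P_c\in Y_\infty$ be a CM point which, away from $p$, is a Heegner point of conductor $c$ attached to $\mathfrak N$, and at which $K_p$ acts through our fixed embedding. By Shimura reciprocity it is defined over $K_{cp^\infty}$, and $P_c\cdot t=\sigma_t(P_c)$ for $t\in\cT$. This formula fixes our normalization of the Artin map. The image of $P_c\beta^n$ on $Y_0(N)$ has conductor $cp^{n+1}$.

For a profinite Galois module $W$, let $\widehat H^1(K_{cp^\infty},W)$ be the inverse limit of the cohomology groups of its finite quotients. By (Res), $\bar\rho$ has no invariants over $K_{cp^\infty}$. So for every module $W$ considered below and every $s$, inflation--restriction gives
\begin{equation}\label{eq:descent}
H^1(K_{cp^s},W)=\widehat H^1(K_{cp^\infty},W)^{\cT_s}.
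\end{equation}
For the same reason, these groups have no $p$-torsion when $W$ is $\cO$-free.

Call $\xi\in\widehat H^1(K_{cp^\infty},\tH)$ \emph{equivariant} if $\sigma_t\xi=\xi\cdot t$ for all $t\in\cT$. Equivalently, the classes $\xi(v):=\ev_v(\xi)$ satisfy $\xi(tv)=\sigma_t\xi(v)$. Let $v\in\Pi_x$ be a test vector of level $s$. By \eqref{eq:descent}, $\xi(v)$ descends to $H^1(K_{cp^s},\TT_x\otimes\chi)$. We let $\xi(v,\chi)$ be its corestriction to $K$, and extend this definition linearly to $\Pi_x[1/p]$. Replacing $s$ by $s+1$ multiplies both $\xi(v,\chi)$ and $\ell_i(v,\chi)$ by $p$.

\begin{proposition}\label{prop:pairs}
Equivariant classes $\xi$ correspond bijectively to pairs $y_1,y_2\in H^1(K,\TT_c^\ac)$, in such a way that
\[
\xi(v,\chi)=\ell_1(v,\chi)\,y_1(x,\chi)+\ell_2(v,\chi)\,y_2(x,\chi)
\]
for all points $x$, all characters $\chi$ and all test vectors $v$.
\end{proposition}

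\begin{proof}
By Theorem~\ref{thm:emerton}, giving $\xi$ is the same as giving compatible $R[\cT]$-linear maps $\Pi/\m^n\to H^1(K_{cp^\infty},\TT/\m^n)$. By Theorem~\ref{thm:local}, this is the same as giving two trace-compatible sequences of $\cT_s$-invariant classes $y_{i,s}=\xi(e_{i,s})$, where $e_{i,s}$ is $1_{\cT_s}$ in the $i$-th copy. By \eqref{eq:descent} and Shapiro's lemma, such a sequence is an element $y_i\in H^1(K,\TT_c^\ac)$.

We check the formula for $v\in\Pi_x$ modulo $\varpi^n$. Modulo $\varpi^n$, the vector $v$ is a finite linear combination of $\cT$-translates of $\chi1_{\cT_s}$ in the two copies. Translation by $u$ multiplies both sides by $\chi(u)^{-1}$. So we may take $v=\chi1_{\cT_s}$ in the $i$-th copy, which has $\ell_i=1$ and other period $0$. For large $s'$ we have $v\equiv\sum_{t\in\cT_s/\cT_{s'}}\chi(t)\,te_{i,s'}$. Hence $\xi(v,\chi)$ restricts to $\sum_{\sigma\in\cG_c/\cT_{s'}}\chi(\sigma)\sigma y_{i,s'}$, which is the restriction of $y_i(x,\chi)$.
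\end{proof}

For a point of $Y_U$ over a field $F$, the cycle class and the Hochschild--Serre spectral sequence give an element of $H^1(F,H_U)$. These elements are compatible with pushforward and with the actions of $G$ and of the Galois group. For CM points they are unramified outside $Np$, since such points extend to the smooth integral model. So $P_c$ defines an equivariant class $\xi_c$, and we put
\[
\fz_c(v,\chi):=\xi_c(v,\chi).
\]

\subsection{Comparison with the cycles of Bertolini--Darmon--Prasanna}
Let $x$ come from a newform $g$ of weight $k$, and let $W_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. Its $\cT$-eigenlines have the characters $(t/\bar t)^j$ with $|j|<k/2$. A vector of $\Pi_x[1/p]$ is \emph{locally algebraic} if it lies in the image of a $U$-equivariant map $W_k\to\Pi_x[1/p]$ for some $U$. A \emph{parametrization} is a Hecke and Galois equivariant map $\pr:\tH\otimes_UW_k\to V_g$.

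Suppose that $\cT_s\subset U$, and that $w\in W_k$ satisfies $tw=\chi(t)^{-1}w$ for $t\in\cT_s$. Then $w$ is a section of $\mathcal W_k\otimes\chi$ at the image of $P_c$, defined over $K_{cp^s}$. Take its Gysin class, apply $\pr$ and corestrict to $K$. We call the result $\fz_c(\pr,w,\chi)\in H^1(K,V_g\otimes\chi)$.

By \cite[\S\S3.4--3.5]{JLZ}, the \'etale realization of a generalized Heegner cycle, projected to a CM eigenspace, is the Gysin class of such an eigenvector. The point $P_c\,a$ on $Y_U$ is the point $P_c$ on $Y_{aUa^{-1}}$, for $a\in G$. So the cycles of all conductors $cp^n$ are covered.

\begin{proposition}\label{prop:compare}
Let $q_1,\dots,q_\delta$ be a basis of $\Hom_{G_\QQ}(\VV_x,V_g)$. Parametrizations correspond bijectively to $\delta$-tuples of maps $\iota_a\in\Hom_U(W_k,\Pi_x[1/p])$, by the rule $\pr(h\otimes w)=\sum_aq_a\ev_{\iota_a(w)}(h)$. We have
\[
\fz_c(\pr,w,\chi)=\sum_aq_a\,\fz_c(\iota_a(w),\chi).
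\]
If $g$ is new at $N$, then $\delta=1$.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:emerton} gives $\Hom^{\rm cts}_{R[G_\QQ]}(\tH,V_g)=\Hom_{G_\QQ}(\VV_x,V_g)\otimes\Pi_x[1/p]$, which proves the first claim. Choose a stable lattice $W^\circ$ containing $w$, and a level at which $W^\circ/\varpi^n$ is constant. The projection formula at that level shows that, over $K_{cp^\infty}$, the Gysin class of $w$ is the image of $\xi_c\otimes w$ modulo $\varpi^n$. The second claim follows by \eqref{eq:descent}. If $g$ is new at $N$, the union over $U$ of the spaces of parametrizations is an irreducible representation of $G$, namely the local component of $g$. It is a sum of $\delta$ copies of one representation, so $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $(\bz_c^{(1)},\bz_c^{(2)})$ be the pair attached to $\xi_c$ by Proposition~\ref{prop:pairs}. It satisfies \eqref{eq:main}, in fact at all points and for all test vectors.

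The difference of two solutions corresponds to an equivariant $\xi$ with $\xi(v,\chi)=0$ whenever $x$ has weight two, $v$ is smooth and $\chi$ has finite order. Let $U$ be pro-$p$ and choose $s$ with $\cT_s\subset U$. The image of $\xi$ descends to $\xi_U\in H^1(K_{cp^s},H_U)$. For every parametrization, all isotypic components of $\pr(\xi_U)$ under $\Gal(K_{cp^s}/K)$ vanish. As $H_U\otimes\overline\QQ_p$ is a sum of representations $V_g$, the class $\xi_U$ is torsion, hence zero. This holds for all $U$, so $\xi=0$.
\end{proof}

\section{Two classes are necessary}\label{sec:optimal}
In this section $c=1$. We write $\loc$ for restriction to the places of $K$ above $p$.

\subsection{Heegner points in weight two}\label{subsec:wt2}
Let $\mathfrak X$ be the set of classical points of weight two that are supercuspidal at $p$.

\begin{lemma}\label{lem:dense}
An element of $R$ that vanishes on $\mathfrak X$ is zero. In particular, $\cR$ is reduced.
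\end{lemma}

\begin{proof}
We follow \cite[\S7]{Sc}. Choose $Y_0\in M_2(\Zp)$ of trace zero, with irreducible characteristic polynomial modulo $p$. Define a homomorphism $\psi:\sK(n)\to\ZZ/p^n$ by $1+p^nY\mapsto\mathrm{tr}(Y_0Y)$. It is surjective on $\sK(n)\cap aN_Ba^{-1}$ for every $a\in\sK$. By Mackey's formula, no non-trivial character that factors through $\psi$ occurs in a principal series.

Let $W$ be the quotient of $\cO[\ZZ/p^n]$ by its norm element, with $\sK(n)$ acting through $\psi$. Then $\tH\otimes_{\sK(n)}W$ is $\cO$-free, and only points of $\mathfrak X$ occur in it. It is therefore killed by the given element of $R$. The augmentation $W\to\cO/p^n$ shows that it surjects onto $H_{\sK(n)}/p^n$. The inverse limit of these quotients is $\tH$.
\end{proof}

Let $x\in\mathfrak X$ come from $g$. Let $E$ be the Hecke field of $g$, and $A/\QQ$ an associated abelian variety with an action of $\cO_E$. Let $\pi_A$ be the space of $\QQ$-morphisms from compactified modular curves of all levels to $A$ that send the cusps to $0$, tensored with $\QQ$. It is a model over $E$ of the finite part of the automorphic representation of $g$ \cite[\S3.2]{YZZ}.

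Its vectors $\varphi$ of level $\Gamma_0(N)$ away from $p$ span the parametrizations of $g$. For $\chi$ of finite order, the corresponding class of Proposition~\ref{prop:compare} is a non-zero multiple of the Kummer image of
\[
\Hg_\chi(\varphi)=\int_\cG\chi(\sigma)\,\sigma\varphi(P)\,d\sigma\in A(K_{p^\infty})\otimes_{\cO_E}\overline\QQ,
\]
where $P=P_1$. In particular, $\loc\,\fz(v,\chi)$ lies in the Bloch--Kato subspace $H^1_f$ for all smooth $v$.

The next lemma is a variant of Mazur's conjecture, proved by the method of \cite{Cor}.

\begin{lemma}\label{lem:nonzero}
For all but finitely many $\chi$ of finite order, $\Hg_\chi(\varphi)\neq0$ for some $\varphi$ of level $\Gamma_0(N)$ away from $p$.
\end{lemma}

\begin{proof}
Suppose that this fails for infinitely many $\chi$. We may assume that they have the same restriction $\chi_0$ to $\Delta$. Let $E'=E(\chi_0,\mu_p)$, and let $p^r$ be the number of $p$-power roots of unity in $E'$.

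\emph{Step 1: a sum of bounded length.} A value of $\chi$ that is not in $E'$ has trace zero to $E'$. The subgroup $\chi^{-1}(E'^\times)$ is $\Delta\times\cT_{n+1}$, with $n=n(\chi)\to\infty$. Taking traces, we find that the integral of $\chi(\sigma)\sigma\varphi(P)$ over this subgroup vanishes for all $\varphi\in\pi_A\otimes_EE'$ of the given tame level.

For large $n$, the map $b\mapsto\chi(t_{p^nb})$ is a character $\psi$ of $\ZZ/p^r$. We may assume that $\psi$ does not depend on $\chi$. By the Kirillov model, there is a non-zero $\varphi$ as above with $\mat1b01\varphi=\psi(b)^{-1}\varphi$ for $b\in\Zp$. By \eqref{eq:limit}, $\cT_{n+1}$ acts on $\beta^n\varphi$ through $\chi^{-1}$ once $n$ is large. Hence
\begin{equation}\label{eq:relation}
\sum_{\delta\in\Delta}\chi_0(\delta)\,\varphi(\delta(P)\beta^n)=0\qquad\text{for infinitely many }n.
\end{equation}

\emph{Step 2: ramified primes.} For each prime $q\neq p$ that ramifies in $K$, let $\varpi_q$ be a uniformizer of $K_q$. Its Artin symbol $\sigma_q\in\cG$ has order at most two. Let $\Delta_1\subset\Delta$ be the subgroup generated by the $\sigma_q$, and put $\varphi'=\prod_q(1+\chi_0(\sigma_q)\varpi_q)\varphi$. The vector $\varphi$ is spherical at $q$, and $\varpi_q$ together with $\PGL_2(\ZZ_q)$ generates $\PGL_2(\QQ_q)$. So $\varpi_q$ does not preserve the spherical line, and $\varphi'\neq0$.

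After scaling, $\varphi'$ is a $\QQ$-morphism from a compactified modular curve $X'$ to $A'=A\otimes_{\cO_E}\cO_{E'}$. It is non-constant on every geometric component, because $G_\QQ$ permutes these transitively. Let $D\subset\Delta$ represent $\Delta/\Delta_1$, and consider
\[
\Psi:X'^D\to A',\qquad(Q_\delta)\mapsto\sum_{\delta\in D}\chi_0(\delta)\varphi'(Q_\delta).
\]
By \eqref{eq:relation} and Shimura reciprocity, there are lifts $Q^{(n)}\in X'^D$ of the points $(\delta(P)\beta^n)_{\delta\in D}$ such that $\Psi(Q^{(n)})$ is a torsion point of $A'(K_{p^\infty})$. There are only finitely many such torsion points, since primes $\ell\neq p$ that are inert in $K$ split completely in $K_{p^\infty}/K$. As $\Psi$ is non-constant on every component, it remains to show that the $j$-invariants of the $Q^{(n)}$ are Zariski dense in $\mathbb A^D$.

\emph{Step 3: density.} By the Andr\'e--Oort theorem for $\mathbb A^D$ \cite{Pi}, a non-dense infinite sequence of CM points has a subsequence on which one coordinate is constant, or on which two coordinates are related by an isogeny of fixed degree. The first is impossible, since the conductors $p^{n+1}$ grow.

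In the second case there are $\delta\neq\delta'$ in $D$ such that, for infinitely many $n$, the image of $\delta'/\delta$ in $\mathrm{Pic}(\ZZ+p^{n+1}\cO_K)$ is the class of an invertible integral ideal of fixed norm. A generator of this ideal at $p$ lies in $\Zp[p^{n+1}\theta]$ and has norm of fixed valuation, so it tends to $1$ in $\cT$. The part prime to $p$ may be assumed to be a fixed ideal $\mathfrak b$ of $\cO_K$. In the limit, $\delta'/\delta$ is the Artin symbol of $\mathfrak b^{\pm1}$ in $\cG$.

This symbol has finite order. So a power of $\mathfrak b$ is generated by an element of $K^\times\cap\Qp^\times=\QQ^\times$, the intersection being taken in $K_p$. Thus $\mathfrak b=\bar{\mathfrak b}$, and $\mathfrak b$ is a rational multiple of a product of ramified primes. Hence $\delta'/\delta\in\Delta_1$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:log}
If $\Hg_\chi(\varphi)\neq0$, then its Kummer image in $H^1(K_p,V_g\otimes\chi)$ is non-zero.
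\end{lemma}

\begin{proof}
Compare \cite{BSW}. Let $E'\subset\overline\QQ$ be a number field containing $E$, the values of $\chi$ and the coefficients of $\varphi$. Let $B/K$ be the twist of $A\otimes_{\cO_E}\cO_{E'}$ by $\chi$. A multiple of $\Hg_\chi(\varphi)$ is a non-torsion point $Q\in B(K)$. Let $\Omega\neq0$ be an invariant differential on $B_{\overline\QQ}$ on which $E'$ acts through its given embedding. If the local Kummer image vanishes, then $\log_\Omega Q=0$.

The $p$-adic analytic subgroup theorem \cite[Theorem 2.2]{FP} says that an algebraic point whose logarithm is non-zero and lies in a $\overline\QQ$-rational subspace of the Lie algebra belongs to an algebraic subgroup with Lie algebra in that subspace. So $\Omega$ vanishes on the identity component $B_0$ of the Zariski closure of $\ZZ Q$. It then vanishes on $B_1=\cO_{E'}B_0$. Thus $B_1$ is a proper, non-zero, $\cO_{E'}$-stable abelian subvariety defined over $K$. Its rational homology is a line in the two-dimensional $E'$-space $H_1(B(\mathbb C),\QQ)$. This gives a $G_K$-stable line in $V_g\otimes\chi$, contrary to (Res).
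\end{proof}

By a \emph{branch} we mean the set of characters of $\cG$ with a given restriction to $\Delta$.

\begin{lemma}\label{lem:norms}
Let $x\in\mathfrak X$ and $y\in H^1(K,\TT^\ac)$. If $\loc\,y(x,\chi)\in H^1_f$ for all but finitely many $\chi$ of finite order in a branch, then $\loc\,y(x,\chi)=0$ for all but finitely many of them.
\end{lemma}

\begin{proof}
Let $F_\infty=\bigcup F_n$ be a completion of $K_{p^\infty}$ above $p$. It is deeply ramified. By Coates--Greenberg \cite[Proposition 4.3]{CG}, the image of the Kummer map in $H^1(F_\infty,A[p^\infty])$ is the image of $H^1(F_\infty,A^+)$. Here $A^+$ is the image of the kernel of the maximal potentially unramified quotient of $V_pA$.

The Weil--Deligne representation of $V_g|_{G_{\Qp}}$ is irreducible \cite{Sa}, so $V_g$ has no such quotient. The Kummer map is therefore surjective on the component of $A[p^\infty]$ corresponding to $V_g$, and the same holds for the dual abelian variety. By Tate duality, $\varprojlim_nH^1_f(F_n,T_g)=0$, where $T_g\subset V_g$ is the lattice given by the Tate module.

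Choose $a\in\cO'[[\cG]]$ that is non-zero on the given branch and vanishes on the other branches and at the exceptional characters. Then $a\cdot\loc\,y(x)$ lies in $H^1_f$ at every finite layer. So it is killed by every map $\TT_x\to T_g$. Since $a$ has finitely many zeros on the branch, the lemma follows.
\end{proof}

\subsection{Independence}
\begin{proposition}\label{prop:indep}
The classes $\bz^{(1)},\bz^{(2)}$ are linearly independent over $\cR$, even after applying $\loc$.
\end{proposition}

\begin{proof}
Suppose that $a_1\loc\,\bz^{(1)}+a_2\loc\,\bz^{(2)}=0$ with, say, $a_2\neq0$. By Lemma~\ref{lem:dense}, there are $x\in\mathfrak X$ and a branch on which $a_2(x,\cdot)$ is not identically zero. For all but finitely many $\chi$ of finite order in this branch, $a_2(x,\chi)\neq0$. Then \eqref{eq:main} shows that every $\loc\,\fz(v,\chi)$ is a multiple of $\loc\,\bz^{(1)}(x,\chi)$.

By Lemmas~\ref{lem:nonzero} and~\ref{lem:log} and Proposition~\ref{prop:compare}, after removing finitely many more $\chi$, some smooth $v$ has $0\neq\loc\,\fz(v,\chi)\in H^1_f$. Hence $\loc\,\bz^{(1)}(x,\chi)$ is a non-zero element of $H^1_f$ for all but finitely many of these $\chi$. This contradicts Lemma~\ref{lem:norms}.
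\end{proof}

We also need to know that the local periods satisfy no linear relation over $R$, even for a fixed character.

\begin{lemma}\label{lem:periods}
Let $\chi$ be locally algebraic with values in $\cO$, and let $a_1,a_2\in R$. Suppose that $a_1(x)\ell_1(v,\chi)+a_2(x)\ell_2(v,\chi)=0$ for all classical $x$ and all locally algebraic test vectors $v$. Then $a_1=a_2=0$.
\end{lemma}

\begin{proof}
Suppose that $\chi(t)=(t/\bar t)^j$ on $\cT_s$, and fix an even $k>2|j|$. Let $w\neq0$ be a $\chi^{-1}$-eigenvector for $\cT_s$ in a $\sK$-stable lattice $W^\circ\subset W_k$. Fix representatives for $\cT/\cT_s$, including $1$. With these, \eqref{eq:periods} defines $R$-linear forms $\ell_i$ on all of $\Pi$. For $m\in\TT$, let $h\in\tH=\Hom_R(\Pi,\TT)$ be the map $v\mapsto(a_1\ell_1(v)+a_2\ell_2(v))m$.

Let $U=\cT_s\sK(n)$ with $n\geq1$. By the hypothesis and Proposition~\ref{prop:compare}, every parametrization kills $h\otimes w\in\tH\otimes_UW^\circ$. This module is $\cO$-free, and over $\overline\QQ_p$ it is a sum of representations $V_g$. So $h\otimes w=0$. Letting $n\to\infty$, we get $h\otimes w=0$ in $\tH\otimes_{\cT_s}W^\circ$.

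There is a $\cT_s$-equivariant map $W^\circ\to\cO w$ sending $w$ to $p^aw$ for some $a$. It follows that $p^ah(v)=0$ for every $\chi^{-1}$-eigenvector $v\in\Pi$ of $\cT_s$. Taking $v=\chi1_{\cT_s}$ in the $i$-th copy gives $p^aa_im=0$. Since $m$ is arbitrary and $\TT$ is faithful without $p$-torsion, $a_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The Galois cohomology of $\rho\otimes_R\cR$ over $K$ is a perfect complex $C^\bullet$ of $\cR$-modules. For a finite $\cR$-module $M'$, the complex $C^\bullet\otimes^{\mathbf L}M'$ computes the cohomology of $\rho\otimes_RM'$ \cite[\S\S3.4, 4.2]{Ne}. Since $\cR$ is reduced, generic freeness and Proposition~\ref{prop:indep} give a non-zero-divisor $\fd\in p\cR$ such that, over $\cR[1/\fd]$:
\begin{itemize}
\item $M\otimes_R\cR$ and all cohomology modules of $C^\bullet$ are projective;
\item $\bz^{(1)},\bz^{(2)}$ form a basis of a direct summand of $\mathsf H:=H^1(K,\TT^\ac)[1/\fd]$.
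\end{itemize}
Then $\mathsf H$ is projective, and its formation commutes with base change to finite $\cR$-algebras. This proves (i).

For (ii), enlarge $\cO$ so that it contains the values of $\chi$. Put $R'=R[1/\fd(\chi)]$ and $\mathsf H'=\mathsf H\otimes_\chi R'$, and view $y$ in $\mathsf H'$. Let $\mu$ be an $R'$-linear form on $\bigwedge^2\mathsf H'$. For large $n$, the elements $\fd(\chi)^n\mu(y\wedge\bz^{(i)})$ are the images of elements $a_i\in\fd(\chi)R$.

At a classical point with $\fd(x,\chi)\neq0$, the hypothesis and \eqref{eq:main} give $a_1(x)\ell_1(v,\chi)+a_2(x)\ell_2(v,\chi)=0$. At the other points $a_1$ and $a_2$ vanish. So $a_1=a_2=0$ by Lemma~\ref{lem:periods}. As $\mu$ is arbitrary, $y\wedge\bz^{(1)}=y\wedge\bz^{(2)}=0$. Since the $\bz^{(i)}$ are locally part of a basis, $y=0$ in $\mathsf H'$.

For (iii), fix $x$. On the locus $\fd(x,\cdot)\neq0$ of the character space, $y(x,\cdot)$ is an analytic section of the vector bundle defined by $\mathsf H$. This locus meets each branch in the empty set or in an open disc with finitely many points removed. By (ii), the section vanishes at the locally algebraic characters in it. These accumulate at every character of finite order, so the section is zero.
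\end{proof}

\section{Coleman families}\label{sec:coleman}

Let $k$ be the weight of $f$, and write the weight variable as $\kappa=k+e_0u$ with $e_0\in\cO$ small. We call $\kappa$ \emph{classical} if it is an integer $\geq2$ in the disc with $\kappa\equiv k\pmod{2(p-1)}$. Let $\nu:\Zp^\times\to\Lambda^\times$ be the character that specializes to $a\mapsto a^{\kappa/2-1}$ at classical weights. Since the slope is constant, $\bl$ is a unit of $\Lambda$ times a scalar of valuation $h$.

Let $I\subset\sK$ be the upper triangular Iwahori subgroup, so that $Y_I=Y_0(Np)$. Let $\mathcal A$ be the module of power series in $b$ with coefficients in $\Lambda$ tending to zero. An element $a=\mat{a_1}{a_2}{a_3}{a_4}$ of $I$ acts on it by
\[
(a^{-1}F)(b)=\nu\!\left(\frac{(a_3b+a_4)^2}{\det a}\right)F\!\left(\frac{a_1b+a_2}{a_3b+a_4}\right).
\]
In a classical weight, the polynomials of degree at most $\kappa-2$ span a copy of $W_\kappa$.

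Let $\mathcal D$ be the $\Lambda$-dual of $\mathcal A$. By the dual of \eqref{eq:control}, $\Hom_I^{\rm cts}(\tH,\mathcal D)$ is the $\m$-part of the overconvergent \'etale cohomology of $Y_0(Np)$, in its self-dual twist. Over a small disc, its $\f$-eigenspace has rank two and specializes to the classical eigenspaces after inverting $p$ \cite[Theorem 4.6.6]{LZ}. We define $\TT_\f$ to be the $\Lambda$-dual of this eigenspace. It is reflexive, hence free, and it is isomorphic to $\rho\otimes_R\Lambda$. Evaluation gives an $I$-equivariant map
\[
\Phi:\mathcal A\longrightarrow\Hom^{\rm cts}_{R[G_\QQ]}(\tH,\TT_\f).
\]
In a classical weight, its restriction to $W_\kappa$ is the $\f(\kappa)$-isotypic projection $\pr_\kappa$. The equation $U_p=\bl$ reads
\begin{equation}\label{eq:Up}
\bl\,\Phi(F)=\sum_{a=0}^{p-1}\mat pa01\Phi\big(F(a+pb)\big).
\end{equation}

The module $\Hom_{R[G_\QQ]}(\TT,\TT_\f)=\Hom_R(M,\Lambda)$ is reflexive. It is non-zero because $\Phi\neq0$, and it has rank at most one because $f$ is new at $N$. So it has a basis $q$, which identifies the target of $\Phi$ with $\Pi\,\widehat\otimes_R\Lambda=\cC_0(\cT,\Lambda)^2$. We define $\bz_c^{(i)}(\f)$ as the image of $\bz_c^{(i)}$ under $q$.

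For classical $\kappa$, $s\geq1$ and $|j|<\kappa/2$, put
\[
w_{s,j}=(1+p^s\theta b)^{\kappa/2-1+j}(1-p^s\theta b)^{\kappa/2-1-j}\in W_\kappa .
\]
This is a CM eigenvector at the point $P_c\beta^{s-1}$ of $Y_0(Np)$, which has conductor $cp^s$. If $\chi(t)=(t/\bar t)^j$ on $\cT_s$, let $\fz_{\f(\kappa),cp^s}^\chi\in H^1(K_{cp^s},V_{\f(\kappa)}\otimes\chi)$ be the image of its Gysin class under $\pr_\kappa$. The interpolation property in Theorem~\ref{thm:C} is
\begin{equation}\label{eq:coleman}
\fz_{\f,c}(\kappa,\chi)=\bl(\kappa)^{1-s}\,\mathrm{cor}_{K_{cp^s}/K}\big(\fz_{\f(\kappa),cp^s}^\chi\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Call a function $F:\Zp\to\Lambda$ \emph{$n$-integral} if $F(a+p^nb)\in\mathcal A$ for all $a$. For such $F$, put
\[
\Phi(F)=\bl^{-n}\sum_{a=0}^{p^n-1}\mat{p^n}a01\Phi\big(F(a+p^nb)\big)\in\bl^{-n}\cC_0(\cT,\Lambda)^2 .
\]
By \eqref{eq:Up}, this does not depend on $n$. It is $I$-equivariant, since $I$ permutes the cosets $\mat{p^n}a01I$.

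The subgroup $\cT_1\subset I$ acts simply transitively on $\Zp$, with $t_b\cdot0=b$. A direct calculation shows that it fixes the vector $\nu(1-p^2db^2)\in\mathcal A$. So for locally analytic functions $\phi$ on $\cT_1$, the formula
\[
v(\phi)=\Phi\big(\phi(t_b)\,\nu(1-p^2db^2)\big)
\]
defines a $\cT_1$-equivariant map. In weight $\kappa$, the vector $v(\chi1_{\cT_s})$ is a test vector of level $s$. Moreover, $\chi1_{\cT_s}=\sum_{t\in\cT_s/\cT_{s+1}}\chi(t)\,t(\chi1_{\cT_{s+1}})$. Hence the level $s$ periods
\[
\cL_i(\kappa,\chi):=\ell_i\big(v(\chi1_{\cT_s}),\chi\big)
\]
do not depend on $s$.

If $\kappa$, $\chi$ and $s$ are as in \eqref{eq:coleman}, the definitions give $v(\chi1_{\cT_s})=\bl(\kappa)^{1-s}\beta^{s-1}\Phi(w_{s,j})$. So \eqref{eq:coleman} follows from Theorem~\ref{thm:A} and Proposition~\ref{prop:compare}.

It remains to find the expansions. Write $t_b=\gamma^{l(b)}$. Up to a unit, $l(b)=\sum_{i\geq0}(p^2d)^ib^{2i+1}/(2i+1)$, and this series lies in $b+p\Zp\langle b\rangle$. Let $\phi_m$ be the function $\binom{l/p^e}m$ on $\cT_{1+e}$, extended by zero.

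By Amice's theorem \cite[\S I.4]{Col}, the function $\lfloor m/p^n\rfloor!\binom bm$ is $n$-integral. For $n=\mathsf n(m)$ the factorial is a unit, so $b\mapsto\phi_m(t_b)$ is $(e+\mathsf n(m))$-integral. Therefore $\bl^{e+\mathsf n(m)}v(\phi_m)$ is a pair $(\phi_{1,m},\phi_{2,m})$ in $\cC_0(\cT,\Lambda)^2$. Fix representatives for $\cT/\cT_{1+e}$ and put
\[
b_{i,m}=\sum_{u\in\cT/\cT_{1+e}}\phi_{i,m}(u)\,[\sigma_u]^{-1}\in\Lambda[[\cG_c]].
\]
The sum converges because $\phi_{i,m}$ vanishes at infinity. The Mahler expansion $\chi1_{\cT_{1+e}}=\sum_m(\chi(\gamma)^{p^e}-1)^m\phi_m$ converges in the locally analytic topology. Applying $v$ and $\ell_i$ to it gives the stated expansion of $\cL_i$, which also shows that $\cL_i$ is analytic.

Finally, let $p^e$ kill the $p$-part of $\Delta$, and let $\gamma_\ac$ generate $\Gamma_\ac$. The image of $\gamma^{p^e}$ in $\cG$ lies in $\Gamma_\ac$. So, after restriction to $K_c$, the element $(\gamma^{p^e}-1)^m$ is an integral multiple of $(\gamma_\ac-1)^m$. The coefficient of $(\gamma_\ac-1)^n$ in $\fz_{\f,c}$ therefore has denominator dividing $\bl^{e+\mathsf n(n)}$. This is the last assertion.
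\end{proof}

\end{document}
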